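\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\ModKU}{\mathrm{Mod}_{\mathrm{KU}}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\patch}{\mathrm{patch}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
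\newcommand{\cB}{\mathcal{B}}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Operator $K$-theory of locally compact sober spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L35, Secondary: 19K35, 06D22, 54B40, 18F70}
\keywords{Locally compact sober spaces, primitive ideal spaces, cosheaves, operator $K$-theory, patch topology.}

\begin{abstract}
We prove that every second countable, locally compact, sober space is the primitive ideal space of a separable nuclear $C^*$-algebra. We then show that every countable cosheaf of $\KU$-modules on such a space arises as the $K$-theory of the ideals of such an algebra. Consequently, the separable, nuclear, stable, $\cO_\infty$-stable $C^*$-algebras whose ideals satisfy the UCT correspond bijectively to pairs consisting of a space and a cosheaf.
\end{abstract}

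\maketitle
\tableofcontents

\section{Introduction}

The $K$-theory of large categories is guided by a dictionary in which the dualizable $\infty$-category $\Sh(X,\Sp)$ corresponds to the $C^*$-algebra $C_0(X)$, and continuous $K$-theory corresponds to operator $K$-theory, see \cite{Efi24} and \cite{MuN26}. For a locally compact Hausdorff space $X$, both theories compute compactly supported cohomology. Lehner has carried the algebraic half of the dictionary beyond Hausdorff spaces.

\begin{theorem}[\cite{Leh26}, Theorem 1.3]\label{lehner}
For a stably locally compact space $X$ and a dualizable stable $\infty$-category $\mathcal C$ there is an equivalence
\[ K^{\cont}(\Sh(X,\mathcal C))\simeq H_{cs}(X^{\patch};K^{\cont}(\mathcal C)). \]
\end{theorem}

Lehner also asks how far the class of spaces can be enlarged. Local compactness is the obvious outer limit. Without stability, however, there is no locally compact patch space to work with, and the topos of sheaves can fail to be compactly assembled \cite[Example 5.5]{JJ82}.

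On the operator side of the dictionary the corresponding problem is much older. The space underlying a $C^*$-algebra $A$ is its primitive ideal space $\Prim(A)$, whose open sets $U$ parametrize the closed ideals $A(U)$.

\begin{center}
\fbox{\parbox{0.85\textwidth}{\centering Which spaces underlie a separable $C^*$-algebra, and what can the $K$-theory of such an algebra over its space be?}}
\end{center}

We answer both parts of this question completely.

\begin{definition}
Following Kirchberg, a \emph{Dini space} is a second countable, locally compact, sober space. A cosheaf of $\KU$-modules on it is \emph{countable} if all its values have countable homotopy groups. We say that a $C^*$-algebra $A$ is \emph{of Kirchberg type} if it is separable and nuclear, if $A\cong A\otimes\cO_\infty\otimes\mathbb K$, and if every closed ideal of $A$ satisfies the universal coefficient theorem (UCT).
\end{definition}

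It is classical that $\Prim(A)$ is a Dini space when $A$ is separable \cite[\S 3.3 and \S 3.9]{Dix77}. The converse is known as the \emph{inverse problem for primitive ideal spaces}. Bratteli and Elliott solved it for spaces with a basis of compact open sets \cite{BE78}. Harnisch and Kirchberg showed that a sober space $X$ is the primitive ideal space of a separable nuclear algebra if and only if $\cO(X)$ embeds, preserving all joins and meets, into the frame of a locally compact Polish space \cite{HK05}. They left open whether every Dini space has this property. Kirchberg later announced it for stably locally compact spaces, which is the class appearing in Theorem \ref{lehner}. We know of no earlier solution in general.

\begin{theorem}[See Theorem \ref{resolution} and Corollary \ref{inverseproblem}]\label{thmA}
For a sober space $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is second countable and locally compact.
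\item There is an open continuous surjection $P\to X$ from a second countable, locally compact Hausdorff space $P$ of dimension at most one.
\item $X\cong\Prim(A)$ for a separable nuclear $C^*$-algebra $A$.
\item $X\cong\Prim(A)$ for a separable $C^*$-algebra $A$.
\end{enumerate}
\end{theorem}

Write $K(A)$ for the operator $K$-theory of $A$, regarded as a $\KU$-module spectrum. The assignment $K_A\colon U\mapsto K(A(U))$ is a cosheaf on $\Prim(A)$, and it is countable if $A$ is separable. Our main theorem says that there is no further constraint on this cosheaf, and that it is a complete invariant.

\begin{theorem}[See Theorem \ref{maintheorem}]\label{thmB}
The assignment $A\mapsto(\Prim(A),K_A)$ is a bijection between
\begin{itemize}
\item isomorphism classes of $C^*$-algebras of Kirchberg type, and
\item equivalence classes of pairs $(X,\cF)$, where $X$ is a Dini space and $\cF$ is a countable cosheaf of $\KU$-modules on $X$.
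\end{itemize}
\end{theorem}

An equivalence of pairs is a homeomorphism together with an equivalence of cosheaves over it.

\begin{corollary}
For every separable $C^*$-algebra $A$, nuclear or not, there is an algebra of Kirchberg type, unique up to isomorphism, with the same primitive ideal space and the same $K$-theory cosheaf as $A$.
\end{corollary}

\subsection{Motivation}

Let us look at Theorem \ref{thmB} for some particular spaces and cosheaves.

\begin{itemize}
\item If $X$ is a point, then $\cF$ is determined by two countable abelian groups. We recover the Kirchberg--Phillips theorem and the range of its invariant.

\item If $X$ is finite, the homotopy groups of $\cF$ can fail to be a complete invariant, even when all their natural operations are included \cite{MN12}. Algebraic invariants are known to suffice for special classes of spaces, see \cite{MN12}, \cite{BM17} and \cite{DM12}. Retaining the cosheaf of spectra removes the restriction on $X$.

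\item If $X$ is stably locally compact and second countable, we can take $\cF(U)=K(C_0(U^{\patch}))$. We obtain a unique algebra $A_X$ of Kirchberg type with $\Prim(A_X)=X$ and
\[ K(A_X(U))\simeq H_{cs}(U^{\patch};\KU), \]
naturally in $U$. In view of Theorem \ref{lehner}, this is the operator counterpart of $\Sh(X,\Sp)$. For Hausdorff $X$ it is $C_0(X)\otimes\cO_\infty\otimes\mathbb K$. For the directed ray $\overrightarrow{[0,\infty)}$ the cosheaf vanishes, and $A_X$ is R{\o}rdam's purely infinite AH-algebra \cite{Ror04}, \cite{KR05}.

\item If $X$ is stably compact, Verdier duality \cite[Section 3]{Leh26} turns $\cF$ into a sheaf on the de Groot dual of $X$. These sheaves must not be hypercompleted. Dadarlat constructed a continuous field over the Hilbert cube with nonzero $K$-theory, all of whose fibers are $\cO_2$ \cite{Dad09}.

\item If $\cF=0$, the algebra absorbs $\cO_2$ \cite{Gab22}. Kirchberg classified separable, nuclear, stable, $\cO_2$-stable algebras by their primitive ideal spaces \cite{Kir00}, \cite{Gab20}. Theorem \ref{thmA} determines the range of that invariant.
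\end{itemize}

\begin{remark}
By Suslin and Wodzicki \cite{SW92}, $C^*$-algebras are $H$-unital, and the algebraic $K$-theory of a stable $C^*$-algebra is its operator $K$-theory. For $A$ of Kirchberg type, the spectrum $K_A(U)$ is therefore also the continuous $K$-theory of the dualizable $\infty$-category of $H$-unital $A(U)$-modules. We make no claim about the dualizability of $\Sh(X,\Sp)$ itself.
\end{remark}

\subsection{The proof strategy}

The main new ingredient is the open surjection $P\to X$ of Theorem \ref{thmA}, which replaces the map $X^{\patch}\to X$. We construct $P$ in Section \ref{sec:resolution} from a tower of finite graphs whose vertices are labelled by pairs of open sets $a\ll b$. An edge records that part of one set $b$ is covered by a neighbouring set $a$. Such labellings can be subdivided without any compatibility between $\ll$ and intersections.

Section \ref{sec:tight} passes from $C_0(P)$ to an algebra with primitive ideal space $X$ by means of a Toeplitz--Pimsner algebra. This method is due to Harnisch and Kirchberg \cite{HK05}, see also \cite{Kum04}. We include a proof because we also need it for noncommutative coefficient algebras.

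To realize a cosheaf, we write it as a sequential colimit of finite diagrams and realize these over finite spaces. The cosheaf axioms allow us to make the supports shrink at every step. The inductive limit is then an algebra over $X$. A second use of $P$ makes it continuous, so that Section \ref{sec:tight} applies. This argument occupies Section \ref{sec:realize}.

\begin{remark}
The injectivity in Theorem \ref{thmB} is a short deduction from deep theorems of Kirchberg, Gabe, and Dadarlat--Meyer. The finite case in Section \ref{sec:finite} is in essence due to Meyer--Nest \cite{MN09}, see also \cite{Ben14}. Bunke has described $E$-theory over finite spaces and over locally compact Hausdorff spaces in terms of (co)sheaves \cite{Bun26}. What is new here is Theorem \ref{thmA} and the surjectivity in Theorem \ref{thmB}.
\end{remark}

\section{Preliminaries}

\subsection{Locally compact spaces}

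We write $\cO(X)$ for the frame of open sets of $X$. For open sets $U$ and $V$, the relation $U\ll V$ means that every directed open cover of $V$ has a member containing $U$. A sober space is locally compact if and only if every open $V$ is the union of the open sets $U\ll V$. In that case the following facts hold \cite{GHK03}.

\begin{itemize}
\item If $U\ll V$, then $U\ll W\ll V$ for some open $W$.
\item If $U_1\ll V$ and $U_2\ll V$, then $U_1\cup U_2\ll V$.
\item If $U\ll V_1\cup\dots\cup V_r$, then $U\subset U_1\cup\dots\cup U_r$ for some open sets $U_i\ll V_i$.
\end{itemize}

For a Dini space $X$ we fix a countable basis $\cB$ that contains $\emptyset$ and $X$ and is closed under finite unions and intersections. We put $\cB^\times=\cB\setminus\{\emptyset\}$.

A finite poset $S$ is regarded as a space whose open sets are the downward closed subsets. The smallest neighbourhood of $s$ is then $\dn s=\{t\mid t\le s\}$.

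\subsection{Cosheaves}

Let $\ModKU$ be the $\infty$-category of $\KU$-modules. A \emph{cosheaf} on $X$ is a functor $\cF\colon\cO(X)\to\ModKU$ such that $\cF(\emptyset)=0$, the square formed by $U\cap V$, $U$, $V$ and $U\cup V$ is sent to a pushout, and directed unions are sent to colimits. A cosheaf on a Dini space is left Kan extended from $\cB^\times$, because the members of $\cB^\times$ inside a nonempty open set form a directed cover of it.

Let $Q$ be a poset and $G\colon Q\to\ModKU$ a functor. For a downward closed subset $R\subset Q$ we write
\[ G\langle R\rangle=\colim_{q\in R}G(q). \]

\begin{lemma}\label{downsets}
\leavevmode
\begin{enumerate}
\item For downward closed $R_0,R_1\subset Q$, the module $G\langle R_0\cup R_1\rangle$ is the pushout of $G\langle R_0\rangle$ and $G\langle R_1\rangle$ along $G\langle R_0\cap R_1\rangle$.
\item For a cosheaf $\cF$ on a finite poset and an open set $D$, the natural map $\colim_{s\in D}\cF(\dn s)\to\cF(D)$ is an equivalence.
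\end{enumerate}
\end{lemma}

\begin{proof}
A finite chain in $R_0\cup R_1$ lies in any $R_i$ that contains its largest element. So the nerve of $R_0\cup R_1$ is the pushout of the nerves, which gives (1). For (2), use induction on $|D|$. Either $D$ is empty, or it has a largest element, or it is the union of two smaller open sets.
\end{proof}

For $q\in Q$, let $y_q\in\Fun(Q,\ModKU)$ corepresent evaluation at $q$. Its value at $q'$ is $\KU$ if $q\le q'$ and $0$ otherwise. We call a functor \emph{finite} if it lies in the stable subcategory generated by the $y_q$. Finite functors are compact objects.

\subsection{\texorpdfstring{$C^*$}{C*}-algebras over a space}

Ideals are closed and two-sided, and $\cI(A)$ is the frame of ideals of $A$. Homomorphisms are $*$-homomorphisms.

\begin{definition}
An \emph{$X$-algebra} is a $C^*$-algebra $A$ with a frame homomorphism $\cO(X)\to\cI(A)$, written $U\mapsto A(U)$. It is called
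\begin{itemize}
\item \emph{continuous} if this map preserves arbitrary meets,
\item \emph{faithful} if it is injective, and \emph{tight} if it is bijective,
\item \emph{admissible} if $A$ is separable and nuclear and every $A(U)$ satisfies the UCT.
\end{itemize}
A homomorphism $A\to B$ is \emph{equivariant} if it maps each $A(U)$ into $B(U)$.
\end{definition}

If $X$ is sober and $A$ is separable and tight, then $X\cong\Prim(A)$. Over a finite space every algebra is continuous. For a point $x$ and an algebra $D$, we write $i_xD$ for the $X$-algebra with $(i_xD)(U)=D$ if $x\in U$ and $0$ otherwise. Among separable nuclear algebras, the UCT is preserved by $\KK$-equivalences and sequential inductive limits, and it has the two-out-of-three property for extensions.

We regard $K$ as a functor to $\ModKU$, as in \cite{LN18} and \cite{BEL21}. It is homotopy invariant and stable, it sends extensions to fiber sequences, and it preserves inductive limits. Hence $K_A=K(A(-))$ is a cosheaf for every separable $X$-algebra $A$.

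We will use the following results on the bivariant theories $\KK(X)$ and $E(X)$ of separable $X$-algebras.

\begin{theorem}[Meyer--Nest, \cite{MN09}, Sections 3 and 4]\label{MN}
Let $T$ be a finite $T_0$-space.
\begin{enumerate}
\item The functor to $\KK(T)$ is the universal split exact, stable, homotopy invariant functor to an additive category. The category $\KK(T)$ is triangulated by the mapping cone triangles, and $c_0$-sums are countable coproducts in it.
\item If $U_t$ is the smallest neighbourhood of $t$, then $\KK_*(T;i_t\mathbb C,B)\cong K_*(B(U_t))$.
\item Every admissible $T$-algebra lies in the localizing subcategory generated by the $i_t\mathbb C$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Dadarlat--Meyer, \cite{DM12}, Section 3]\label{DM}
Let $X$ be second countable. Let $X_n$ be the finite $T_0$-quotient whose topology is generated by the first $n$ members of a countable basis.
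\begin{enumerate}
\item The map $E(X;A,B)\to\lim_nE(X_n;A,B)$ is surjective.
\item A class in $E(X;A,B)$ is invertible if its image in $E(A(U),B(U))$ is invertible for every open $U$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Kirchberg, Gabe]\label{KG}
Let $A$ and $B$ be separable and nuclear, and let $X$ be second countable.
\begin{enumerate}
\item \cite[Section 5]{Gab20}. For every map $\Phi\colon\cI(A)\to\cI(B)$ that preserves all joins, there is a completely positive map $\theta\colon A\to B$ such that $\theta(I)$ generates the ideal $\Phi(I)$ for every $I$.
\item \cite{Gab22}. If $A$ and $B$ are $X$-algebras and $A$ is continuous, then $\KK(X;A,B)\to E(X;A,B)$ is bijective.
\item \cite{Kir00}, \cite[Theorem F]{Gab24}. Suppose that $A$ and $B$ are algebras over a finite space $T$, and that $B\cong B\otimes\cO_\infty\otimes\mathbb K$ has finitely many ideals. Then every class in $\KK(T;A,B)$ is induced by an equivariant homomorphism.
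\item \cite{Kir00}, \cite[Theorem G]{Gab24}. If $A$ and $B$ are tight, stable, $\cO_\infty$-stable $X$-algebras, then every invertible class in $\KK(X;A,B)$ is induced by an equivariant isomorphism.
\end{enumerate}
\end{theorem}

Statement (3) is a special case of the ideal-related existence theorem. The continuity and compactness hypotheses of that theorem are automatic when $T$ and $\cI(B)$ are finite.

\section{Open resolutions}\label{sec:resolution}

This section is purely topological. Its aim is the following theorem.

\begin{theorem}\label{resolution}
Every Dini space $X$ admits an open continuous surjection $\pi\colon P\to X$ from a second countable, locally compact Hausdorff space $P$ of dimension at most one. If $X$ is compact, then $P$ can be chosen compact.
\end{theorem}

Let $X^+=X\sqcup\{\infty\}$, where the only new open set is $X^+$ itself. This is a compact Dini space that contains $X$ as an open subspace. An open surjection onto $X^+$ restricts to one onto $X$. For the rest of the section we may therefore assume that $X$ is compact, that is, $X\ll X$.

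\subsection{Labelled graphs}

A graph is finite and directed, and it may have loops. We identify it with its geometric realization and use the path metric $d$ in which every edge has length one.

\begin{definition}
A \emph{labelling} of a graph $\Gamma$ assigns open sets $a_v\ll b_v$ of $X$ to each vertex $v$, in such a way that
\begin{equation}\label{cover}
b_v\subset\bigcup_{w\to v}a_w .
\end{equation}
The union is taken over the edges ending in $v$. For a point $y\in\Gamma$, we put $N(y)=b_v$ if $y$ is the vertex $v$, and $N(y)=b_w\cap b_v$ if $y$ lies in the interior of an edge $w\to v$.
\end{definition}

For every open $U\subset X$, the set $\{y\in\Gamma\mid N(y)\subset U\}$ is open. Indeed, it is a union of vertices and open edges, and it contains the open star of each of its vertices.

Let $\sd\Gamma$ be the graph obtained by replacing every edge $e\colon w\to v$ by two edges $w\to m_e\to v$. We regard its vertices as points of $\Gamma$.

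\begin{lemma}[Subdivision]\label{subdivision}
Let $(a,b)$ be a labelling of $\Gamma$, with associated sets $N(y)$. Then $\sd\Gamma$ has a labelling $(\tilde a,\tilde b)$ such that $\tilde a_v=a_v$ for every vertex $v$ of $\Gamma$, and $\tilde b_z\subset N(z)$ for every vertex $z$ of $\sd\Gamma$.
\end{lemma}

\begin{proof}
For a vertex $v$ of $\Gamma$, put $\tilde a_v=a_v$ and choose $\tilde b_v$ with $a_v\ll\tilde b_v\ll b_v$. For an edge $e\colon w\to v$, put $\tilde b_{m_e}=a_w\cap b_v$. By \eqref{cover}, the sets $\tilde b_{m_e}$ for the edges $e$ ending in $v$ have union $b_v$. Since $\tilde b_v\ll b_v$, we can choose $\tilde a_{m_e}\ll\tilde b_{m_e}$ such that the sets $\tilde a_{m_e}$ for these edges cover $\tilde b_v$.

This is condition \eqref{cover} at $v$. At $m_e$ the condition reads $a_w\cap b_v\subset a_w$. Finally, $\tilde b_v\subset b_v=N(v)$ and $\tilde b_{m_e}\subset b_w\cap b_v=N(m_e)$.
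\end{proof}

\begin{construction}[Refinement]\label{refinement}
Let $\Gamma$ be labelled, and label $\sd\Gamma$ as in Lemma \ref{subdivision}. Suppose that for every vertex $z$ of $\sd\Gamma$ we are given an open cover
\[ \tilde b_z=\beta_{z,0}\cup\beta_{z,1}. \]
Let $\Gamma'$ be the graph with vertices $(z,i)$, where $i\in\{0,1\}$, and with four edges $(z',j)\to(z,i)$ over each edge $z'\to z$ of $\sd\Gamma$. Since $\tilde a_z\ll\tilde b_z$, we can choose open sets
\[ a_{z,i}\ll b_{z,i}\ll\beta_{z,i}\qquad\text{with}\qquad\tilde a_z\subset a_{z,0}\cup a_{z,1}. \]
We may moreover require that $a_{z,i}$ contains a prescribed open set that is way below $\beta_{z,i}$. These sets form a labelling of $\Gamma'$, because
\[ b_{z,i}\subset\tilde b_z\subset\bigcup_{z'\to z}\tilde a_{z'}\subset\bigcup_{z'\to z}(a_{z',0}\cup a_{z',1}). \]
The projection $q\colon\Gamma'\to\Gamma$ maps each edge linearly onto half of an edge. In particular $d(qy,qy')\le d(y,y')/2$.
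\end{construction}

\begin{lemma}\label{refinementproperties}
In Construction \ref{refinement} the following hold.
\begin{enumerate}
\item For every $y\in\Gamma'$ there is a vertex $(z,i)$ with $N(y)\ll\beta_{z,i}\subset\tilde b_z\subset N(qy)$.
\item For every vertex $v$ of $\Gamma$, the set $a_v$ is covered by the sets $a_{v'}$, where $v'$ runs through the vertices of $\Gamma'$ over $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $(z,i)=y$ if $y$ is a vertex. Otherwise $qy$ lies in the interior of an edge $e$ of $\Gamma$, and the edge containing $y$ has an endpoint $(z,i)$ with $z=m_e$. In both cases $N(y)\subset b_{z,i}$ and $\tilde b_z\subset N(z)=N(qy)$. Statement (2) holds since $a_v=\tilde a_v\subset a_{v,0}\cup a_{v,1}$.
\end{proof}

\subsection{The tower}

Let $\Gamma_0$ consist of one vertex and one loop, with both labels equal to $X$. We construct labelled graphs
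\[ \Gamma_0\leftarrow\Gamma_1\leftarrow\Gamma_2\leftarrow\cdots \]
by repeated refinement. Each step $\Gamma_{n+1}\to\Gamma_n$ carries out a task of one of two kinds.

\begin{enumerate}[label=(\Alph*)]
\item \emph{Splitting along a pair $U_0,U_1\in\cB$.} We put $\beta_{z,i}=\tilde b_z\cap U_i$ if $\tilde b_z\subset U_0\cup U_1$, and $\beta_{z,i}=\tilde b_z$ otherwise.

\item \emph{Localizing a vertex.} The data are a vertex $v$ of some $\Gamma_k$ with $k\le n$, and sets $U',U\in\cB$ with $U'\ll U\subset a_v$. We put $\beta_{z,0}=\tilde b_z$ and $\beta_{z,1}=\tilde b_z\cap U$. By Lemma \ref{refinementproperties}(2), the sets $\beta_{z,1}$ with $z$ over $v$ have union $U$. We can therefore choose the labels so that the sets $a_{z,1}$ with $z$ over $v$ cover $U'$.
\end{enumerate}

There are countably many tasks of the first kind, and each $\Gamma_k$ gives rise to countably many of the second. We schedule them so that every splitting is carried out infinitely often and every localization at least once.

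\begin{proof}[Proof of Theorem \ref{resolution}]
The limit $Y=\lim_n\Gamma_n$ is compact, metrizable and of dimension at most one. For $p=(p_n)\in Y$ we have $N(p_{n+1})\ll N(p_n)$ by Lemma \ref{refinementproperties}(1). Consider the filter
\[ \mathcal N_p=\{U\in\cO(X)\mid N(p_n)\subset U\text{ for some }n\}. \]

\emph{Construction of $\pi$.} If a directed union belongs to $\mathcal N_p$, then so does one of its members, because $N(p_{n+1})\ll N(p_n)$. Suppose that $V_0\cup V_1\in\mathcal N_p$. Then $U_0\cup U_1\in\mathcal N_p$ for some $U_i\subset V_i$ in $\cB$. Choose $n$ such that $N(p_n)\subset U_0\cup U_1$ and the $n$-th step splits along this pair. The vertex $(z,i)$ that Lemma \ref{refinementproperties}(1) provides for $p_{n+1}$ satisfies $\tilde b_z\subset U_0\cup U_1$. Hence $N(p_{n+1})\subset\beta_{z,i}\subset U_i$, and so $V_i\in\mathcal N_p$.

The set $Y_U=\{p\mid U\in\mathcal N_p\}$ is open in $Y$ for every open $U$. Thus $P=Y\setminus Y_\emptyset$ is compact. For $p\in P$ we have shown that $\mathcal N_p$ is a completely prime filter. As $X$ is sober, it is the neighbourhood filter of a unique point $\pi(p)$. The map $\pi$ is continuous, since $\pi^{-1}(U)=P\cap Y_U$.

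\emph{Lifting points.} We claim that for every vertex $v$ of $\Gamma_k$,
\begin{equation}\label{lifting}
a_v\subset\pi(\{p\in P\mid p_k=v\}).
\end{equation}
Let $x\in a_v$, and let $O_1,O_2,\dots$ be a basis of open neighbourhoods of $x$. Put $v_0=v$. Given a vertex $v_j$ with $x\in a_{v_j}$, choose $U',U\in\cB$ with
\[ x\in U'\ll U\subset a_{v_j}\cap O_{j+1}. \]
The corresponding task of kind (B) produces a vertex $v_{j+1}$ at a higher level, lying over $v_j$, such that
\[ x\in a_{v_{j+1}}\subset b_{v_{j+1}}\subset O_{j+1}. \]
The vertices $v_j$ determine a point $p\in Y$ with $p_k=v$. The filter $\mathcal N_p$ is generated by the sets $b_{v_j}$, which form a neighbourhood basis of $x$. Hence $p\in P$ and $\pi(p)=x$. This proves \eqref{lifting}. The case $k=0$ shows that $\pi$ is surjective.

\emph{Openness.} Let $W\subset P$ be open and let $p\in W$. Each projection at least halves distances, so for large $n$ the set $W$ contains all $p'\in P$ with $d(p'_n,p_n)\le2$. There is a vertex $v$ of $\Gamma_n$ with $d(p_n,v)\le1$ and $N(p_n)\subset b_v$. Since $\pi(p)\in N(p_n)$, condition \eqref{cover} gives an edge $w\to v$ with $\pi(p)\in a_w$. As $d(p_n,w)\le2$, we get $a_w\subset\pi(W)$ from \eqref{lifting}. So $\pi(W)$ is a neighbourhood of $\pi(p)$.
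\end{proof}

\begin{remark}
The bound on the dimension is optimal. If $P$ is zero-dimensional, the images of its compact open subsets form a basis of $X$ consisting of compact open sets.
\end{remark}

\section{From continuous to tight algebras}\label{sec:tight}

A correspondence over $A$ is a right Hilbert $A$-module $M$ with a left action of $A$ by adjointable operators. Its Toeplitz algebra $\cT_M$ is universal for Toeplitz representations. These are pairs consisting of a representation $\sigma$ of $A$ and a bimodule map $t$ on $M$ with $t(\xi)^*t(\eta)=\sigma(\langle\xi,\eta\rangle)$.

\begin{theorem}\label{toeplitz}
Let $M$ be a separable, full correspondence with injective left action over a separable nuclear algebra $A$.
\begin{enumerate}
\item \cite[Theorem 4.4]{Pim97}, \cite[Theorem 7.2]{Kat04}. The algebra $\cT_M$ is nuclear, and $A\to\cT_M$ is injective and a $\KK$-equivalence.
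\item \cite[Theorem 3.1]{FR99}. Suppose that $M=\bigoplus_jM_j$, and let $(\sigma,t)$ be a Toeplitz representation on a Hilbert space $H$. Assume that for every finite set $J$ of indices, $A$ acts faithfully on the orthogonal complement of $\sum_{j\in J}t(M_j)H$. Then the associated representation of $\cT_M$ is faithful.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{tightening}
Let $A$ be a separable, nuclear, continuous and faithful $X$-algebra. Then there are a separable, nuclear, tight $X$-algebra $B\cong B\otimes\cO_\infty\otimes\mathbb K$ and an equivariant homomorphism $A\to B$ such that every map $A(U)\to B(U)$ is a $\KK$-equivalence. In particular $K_A\simeq K_B$, and $B$ is of Kirchberg type if $A$ is admissible.
\end{proposition}

\begin{proof}
By continuity, every ideal $I$ is contained in a smallest ideal of the form $A(U)$, which we call $\Phi(I)$. The map $\Phi$ preserves joins, since the ideals $A(U)$ are closed under joins. Choose $\theta\colon A\to A$ for $\Phi$ as in Theorem \ref{KG}(1). Let $M_0$ be the separated completion of $A\otimes A$ for the inner product
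\[ \langle a\otimes b,a'\otimes b'\rangle=b^*\theta(a^*a')b', \]
and let $M$ be the direct sum of countably infinitely many copies of $M_0$. The closed span of $\langle M,IM\rangle$ is $\Phi(I)$. Thus $M$ is full, and for ideals $I$ and $I'$ we have
\begin{equation}\label{invariant}
IM\subset MI'\iff\Phi(I)\subset I'.
\end{equation}

Let $I=A(U)$. By \eqref{invariant}, the quotient $M/MI$ is a full correspondence over $A/I$ with injective left action. Let $\cT(U)$ be the ideal of $\cT=\cT_M$ generated by $I$. Comparing universal properties gives
\[ \cT/\cT(U)\cong\cT_{M/MI}. \]
In particular $\cT(U)\cap A=A(U)$.

Conversely, let $L$ be any ideal of $\cT$ and put $I=L\cap A$. For $a\in I$ we have $\langle\xi,a\eta\rangle=t(\xi)^*a\,t(\eta)\in I$. Hence $\Phi(I)\subset I$, and so $I=A(U)$ for some $U$. A faithful representation of $\cT/L$ on $H$ gives a Toeplitz representation of $M/MI$ that is faithful on $A/I$. The summands of $M/MI$ give rise to infinitely many pairwise orthogonal subspaces of $H$, each isomorphic to $(M_0/M_0I)\otimes_{A/I}H$. The algebra $A/I$ acts faithfully on each of them. Theorem \ref{toeplitz}(2) now shows that $L=\cT(U)$. Since $A$ is faithful, $U\mapsto\cT(U)$ is an order isomorphism from $\cO(X)$ to $\cI(\cT)$.

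By Theorem \ref{toeplitz}(1), the maps $A\to\cT$ and $A/A(U)\to\cT/\cT(U)$ are $\KK$-equivalences. Extensions of separable nuclear algebras are semisplit, so $A(U)\to\cT(U)$ is a $\KK$-equivalence by the five lemma. We take $B=\cT\otimes\cO_\infty\otimes\mathbb K$.
\end{proof}

\begin{corollary}\label{inverseproblem}
Every Dini space is the primitive ideal space of an algebra of Kirchberg type.
\end{corollary}

\begin{proof}
Choose $\pi\colon P\to X$ as in Theorem \ref{resolution}. The map $\pi^{-1}\colon\cO(X)\to\cO(P)$ is injective. It preserves all meets because it has the left adjoint $W\mapsto\pi(W)$. So $C_0(P)$ is an admissible, continuous and faithful $X$-algebra, and Proposition \ref{tightening} applies.
\end{proof}

This proves Theorem \ref{thmA}. We have shown that (1) implies (2) and (3), and (3) trivially implies (4). Condition (2) implies (1) because open continuous surjections preserve second countability and local compactness. That (4) implies (1) is the classical fact quoted in the introduction.

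\section{Finite spaces}\label{sec:finite}

We write $[-,-]$ for the set of homotopy classes of maps between functors with values in $\ModKU$.

\begin{lemma}\label{finiteKK}
Let $T$ be a finite $T_0$-space. The assignment $A\mapsto K_A$ extends to a functor from $\KK(T)$ to the homotopy category of $\Fun(\cO(T),\ModKU)$. If $A$ is admissible, the map
\[ \KK(T;A,B)\to[K_A,K_B] \]
is bijective for every separable $T$-algebra $B$.
\end{lemma}

\begin{proof}
The extension exists by Theorem \ref{MN}(1). It sends mapping cone sequences to fiber sequences and preserves countable sums. Hence the algebras $A$ for which the map is bijective for all $B$ form a localizing subcategory. The cosheaf of $i_t\mathbb C$ is $y_{U_t}$, so this subcategory contains $i_t\mathbb C$ by Theorem \ref{MN}(2). We conclude by Theorem \ref{MN}(3).
\end{proof}

For an algebra $C$ over a finite poset $S$, let $k_C\colon S\to\ModKU$ be the functor $s\mapsto K(C(\dn s))$. The next lemma realizes maps subject to a support condition $\rho$. We stress that $\rho$ need not respect intersections.

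\begin{lemma}\label{realizemaps}
Let $S$ and $S'$ be finite posets, and let $\rho\colon S\to\cO(S')$ be monotone. Let $C$ be an admissible $S$-algebra, and let $C'$ be a tight $S'$-algebra of Kirchberg type. Then every map $k_C\to K_{C'}\circ\rho$ is induced, up to homotopy, by a homomorphism $C\to C'$ that sends $C(\dn s)$ into $C'(\rho(s))$ for all $s$.
\end{lemma}

\begin{proof}
Let $T$ be the set of subsets of $S$, with the topology generated by the sets $T_t=\{\tau\mid t\in\tau\}$ for $t\in S$. Define $j\colon S\to T$ and $r\colon S'\to T$ by
\[ j(s)=\{t\mid t\ge s\},\qquad r(s')=\{t\mid s'\in\rho(t)\}. \]
We have $j^{-1}(T_t)=\dn t$ and $r^{-1}(T_t)=\rho(t)$. So both maps are continuous, and they turn $C$ and $C'$ into $T$-algebras $j_*C$ and $r_*C'$. The smallest neighbourhood of $j(s)$ is $O_s=\bigcap_{t\ge s}T_t$. It satisfies $j^{-1}(O_s)=\dn s$ and $r^{-1}(O_s)=\rho(s)$.

For an open set $O\subset T$, we have $O_s\subset O$ if and only if $s\in j^{-1}(O)$. By Lemma \ref{downsets}(2), the functor $K_{j_*C}$ is therefore the left Kan extension of $k_C$ along $s\mapsto O_s$. Together with Lemma \ref{finiteKK} this gives
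\[ \KK(T;j_*C,r_*C')\cong[K_{j_*C},K_{r_*C'}]\cong[k_C,K_{C'}\circ\rho]. \]
Now apply Theorem \ref{KG}(3).
\end{proof}

\begin{lemma}\label{realizefinite}
Every finite functor on a finite poset $S$ is equivalent to $k_C$ for a tight $S$-algebra $C$ of Kirchberg type.
\end{lemma}

\begin{proof}
If $C$ is admissible, then $C\oplus\bigoplus_si_s\cO_2$ is admissible and faithful, and it has the same cosheaf. By Proposition \ref{tightening}, a functor that is realized by an admissible algebra is thus also realized by a tight algebra of Kirchberg type.

The class of such functors contains $0$ and $y_s=k_{i_s\mathbb C}$. It is closed under shifts, by suspension and Bott periodicity. It is closed under fibers, because Lemma \ref{realizemaps} with $\rho(s)=\dn s$ represents any map by an equivariant homomorphism, whose mapping cone is admissible.
\end{proof}

\section{Realizing cosheaves}\label{sec:realize}

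Throughout this section, $X$ is a Dini space and $\cF$ is a countable cosheaf on $X$. We also write $\cF$ for its restriction to $\cB^\times$.

\subsection{Shrinking supports}

Fix a sequence $(U^n_0,U^n_1)$ of pairs in $\cB$ in which every pair occurs infinitely often. For $s\in\cB^\times$, define a downward closed subset of $\cB^\times$ by
\[
R_n(s)=
\begin{cases}
\{V\mid V\ll s\text{, and }V\subset U^n_0\text{ or }V\subset U^n_1\}&\text{if }s\subset U^n_0\cup U^n_1,\\
\{V\mid V\ll s\}&\text{otherwise.}
\end{cases}
\]
The assignment $s\mapsto R_n(s)$ is monotone.

\begin{lemma}\label{descent}
The natural map $\cF\langle R_n(s)\rangle\to\cF(s)$ is an equivalence.
\end{lemma}

\begin{proof}
If $R\subset\cB^\times$ is downward closed and closed under binary unions, then it is directed or empty, so $\cF\langle R\rangle\simeq\cF(\bigcup R)$. This settles the second case of the definition.

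In the first case, $R_n(s)$ is the union of the two sets $R^i=\{V\mid V\ll s,\ V\subset U_i^n\}$. The sets $R^0$, $R^1$ and $R^0\cap R^1$ are closed under binary unions. Their unions are $s\cap U^n_0$, $s\cap U^n_1$ and $s\cap U^n_0\cap U^n_1$. The claim follows from Lemma \ref{downsets}(1) and the cosheaf property.
\end{proof}

Let $S\subset\cB^\times$ be a finite subposet and let $C$ be a separable $S$-algebra. For an open set $U\subset X$ we write
\[ C[U]=C(\{s\in S\mid s\subset U\}). \]
This assignment preserves finite meets, but usually not joins. By Lemma \ref{downsets}(2), the functor $H_C=K(C[-])$ on $\cB^\times$ is the left Kan extension of $k_C$. If $R\subset\cB^\times$ is downward closed, the restriction of $H_C$ to $R$ is left Kan extended from $R\cap S$. Hence
\begin{equation}\label{sieve}
H_C\langle R\rangle\simeq K(C(R\cap S)),
\end{equation}
naturally in $R$.

\begin{proposition}\label{system}
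There are finite subposets $S_n\subset\cB^\times$, tight $S_n$-algebras $C_n$ of Kirchberg type, and homomorphisms $\iota_n\colon C_n\to C_{n+1}$ with the following properties.
\begin{enumerate}
\item $\iota_n(C_n[s])\subset C_{n+1}(R_n(s)\cap S_{n+1})$ for all $s\in S_n$. In particular, $\iota_n(C_n[U])\subset C_{n+1}[U]$ for all open $U$.
\item The ideals $C(U)=\varinjlim C_n[U]$ make $C=\varinjlim C_n$ an admissible $X$-algebra with $K_C\simeq\cF$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first write $\cF\simeq\colim_nH_n$ for a sequence of finite functors $H_n$ on $\cB^\times$. To do so, attach shifts of the functors $y_s$ one at a time, so that every homotopy class of $\cF$ is eventually hit and every class in a kernel is eventually killed. This takes countably many steps, as $\cB^\times$ and all homotopy groups involved are countable. Each $H_n$ is left Kan extended from a finite functor on a finite subposet $S_n$.

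We claim that after passing to a subsequence, the restriction of $H_n\to H_{n+1}$ to $S_n$ factors up to homotopy as
\begin{equation}\label{factor}
H_n|_{S_n}\to H_{n+1}\langle R_n(-)\rangle\to H_{n+1}|_{S_n}.
\end{equation}
Suppose that the $n$-th term $H_n$ has been chosen. By Lemma \ref{descent}, the map
\[ \colim_mH_m\langle R_n(-)\rangle\to\colim_mH_m|_{S_n} \]
is an equivalence of functors on $S_n$. Since $H_n|_{S_n}$ is compact, its map to the right-hand side lifts to some $H_m\langle R_n(-)\rangle$. After increasing $m$, the resulting map to $H_m|_{S_n}$ is homotopic to the transition map. We take this $H_m$ as the next term.

By Lemma \ref{realizefinite}, we have $H_n\simeq H_{C_n}$ for a tight $S_n$-algebra $C_n$ of Kirchberg type. In view of \eqref{sieve}, Lemma \ref{realizemaps} applies to the first map in \eqref{factor}, with $\rho(s)=R_n(s)\cap S_{n+1}$. It yields a homomorphism $\iota_n$ satisfying the first statement of (1). The second statement follows because $C_n[U]$ is the sum of the ideals $C_n[s]$ with $s\in S_n$ and $s\subset U$.

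The map $H_{C_n}\to H_{C_{n+1}}$ induced by $\iota_n$ is homotopic to the transition map on $S_n$. By the universal property of the Kan extension, the two maps are homotopic on all of $\cB^\times$. Consequently
\begin{equation}\label{onbasis}
K(C(-))\simeq\colim_nH_{C_n}\simeq\cF\qquad\text{as functors on }\cB^\times.
\end{equation}

It remains to see that $U\mapsto C(U)$ is a frame homomorphism. Clearly $C(\emptyset)=0$ and $C(X)=C$. The intersection of two ideals is their product, and $C_n[U]\,C_n[V]=C_n[U\cap V]$, so binary meets are preserved.

Let $U$ be the directed union of open sets $U_i$, and let $s\in S_n$ with $s\subset U$. The finitely many members of $R_n(s)\cap S_{n+1}$ are way below $s$, so they lie in a common $U_i$. By (1), the ideal $C_n[s]$ maps into $C(U_i)$. Thus directed joins are preserved.

For binary joins it now suffices to consider $U_0,U_1\in\cB$. There are infinitely many $n$ with $(U_0^n,U_1^n)=(U_0,U_1)$, and for these (1) gives
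\[ \iota_n(C_n[U_0\cup U_1])\subset C_{n+1}[U_0]+C_{n+1}[U_1]. \]

So $C$ is an $X$-algebra. It is admissible, since each $C(U)$ is an inductive limit of separable nuclear algebras satisfying the UCT. Both $K_C$ and $\cF$ are cosheaves, so the equivalence \eqref{onbasis} extends to $\cO(X)$.
\end{proof}

\subsection{Restoring continuity}

The algebra $C$ need not be continuous. We correct this by an extension whose ideal has trivial $K$-theory. For an algebra $B$ we write $\Omega B=C_0((0,1),B)$, and we extend its elements by zero to $[0,1]$.

\begin{proposition}\label{continuous}
There is an admissible continuous $X$-algebra $A$ with $K_A\simeq\Omega\cF$.
\end{proposition}

\begin{proof}
Take $S_n$, $C_n$ and $C$ from Proposition \ref{system}, and $\pi\colon P\to X$ from Theorem \ref{resolution}. For $s\in S_n$, let $s^\flat$ be the union of all $s'\in S_{n+1}$ with $s'\ll s$. The assignment $s\mapsto s^\flat$ is monotone, and
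\[ s^\flat\ll s,\qquad\iota_n(C_n[s])\subset C_{n+1}[s^\flat]. \]
Since $\pi$ is open and surjective, $s$ is the directed union of the open sets $\pi(W)$, where $W$ is open with compact closure in $\pi^{-1}(s)$. One of them contains $s^\flat$. So there is a continuous function $g_{n,s}\colon P\to[0,1]$, with compact support in $\pi^{-1}(s)$, such that
\[ s^\flat\subset\pi(g_{n,s}^{-1}(1)). \]

Let $C_{n,s}$ be the quotient of $C_n$ by the ideal $C_n(\{t\mid t\not\ge s\})$, and write $[c]_s$ for the image of $c$ in it. An open set $O\subset S_n$ is the intersection of the sets $\{t\mid t\not\ge s\}$ with $s\notin O$. Hence
\begin{equation}\label{quotientnorm}
\|c+C_n(O)\|=\max_{s\notin O}\|[c]_s\|.
\end{equation}
Put
\[ D_n=\bigoplus_{s\in S_n}C_0(P\times[0,1],\,C_{n,s}\otimes\cO_2). \]
This is a continuous $X$-algebra by means of $\pi$, and each $D_n(U)$ is $\KK$-equivalent to zero. Define a homomorphism $\varphi_n\colon\Omega C_n\to D_n$ by
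\[ \varphi_n(f)_s(p,\lambda)=[f(\lambda\,g_{n,s}(p))]_s\otimes1. \]

Let $U\subset X$ be open. If $s\subset U$, the component $\varphi_n(f)_s$ lies in $D_n(U)$. If $s^\flat\not\subset U$, there is a point $p\notin\pi^{-1}(U)$ with $g_{n,s}(p)=1$, so this component has norm $\sup_\lambda\|[f(\lambda)]_s\|$ modulo $D_n(U)$. Apply \eqref{quotientnorm} to the open sets $\{s\mid s\subset U\}$ and $\{s\mid s^\flat\subset U\}$. The ideal belonging to the second set is mapped into $C_{n+1}[U]$ by $\iota_n$. We obtain
\begin{equation}\label{sandwich}
\|\iota_nf+\Omega C_{n+1}[U]\|\le\|\varphi_n(f)+D_n(U)\|\le\|f+\Omega C_n[U]\|.
\end{equation}

For $f\in\Omega C_n$ with images $f_m\in\Omega C_m$, consider the sequence $(\varphi_m(f_m))_{m\ge n}$. These sequences define a homomorphism
\[ \varphi\colon\Omega C\to\prod_mD_m\Big/\bigoplus_mD_m, \]
where $\prod$ denotes bounded sequences and $\bigoplus$ null sequences. Let $(d_m)$ be any lift of $\varphi(f)$. Then
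\begin{equation}\label{normformula}
\limsup_m\|d_m+D_m(U)\|=\|f+\Omega C(U)\|.
\end{equation}
This follows from \eqref{sandwich} if $f$ comes from a finite stage, and then for all $f$ by density. The case $U=\emptyset$ shows that $\varphi$ is injective.

Let $A\subset\prod_mD_m$ be the preimage of $\varphi(\Omega C)$, and put $A(U)=A\cap\prod_mD_m(U)$. We claim that the sequence
\[ 0\to\bigoplus_mD_m(U)\to A(U)\to\Omega C(U)\to0 \]
is exact. By \eqref{normformula}, the image of $A(U)$ lies in $\Omega C(U)$. Conversely, for $f\in\Omega C(U)$ the same formula shows that any lift of $\varphi(f)$ can be moved into $\prod_mD_m(U)$ by adding a null sequence.

The assignment $U\mapsto A(U)$ preserves joins, because both outer terms of this sequence do. It preserves arbitrary meets, because every $D_m$ is continuous. So $A$ is a continuous $X$-algebra. The exact sequence is natural in $U$, and its left term is nuclear and $\KK$-equivalent to zero. Hence $A$ is admissible and $K_A\simeq K_{\Omega C}\simeq\Omega\cF$.
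\end{proof}

\section{The main theorem}

\begin{theorem}\label{maintheorem}
Let $X$ be a Dini space and let $\cF$ be a countable cosheaf of $\KU$-modules on $X$. Then there is a tight $X$-algebra $A$ of Kirchberg type with $K_A\simeq\cF$. It is unique up to equivariant isomorphism.
\end{theorem}

\begin{proof}
\emph{Existence.} Proposition \ref{continuous}, applied to $\Sigma\cF$, gives an admissible continuous $X$-algebra $A'$ with $K_{A'}\simeq\cF$. With $P$ as in Theorem \ref{resolution}, the algebra $A'\oplus(C_0(P)\otimes\cO_2)$ has the same properties and is also faithful. Now apply Proposition \ref{tightening}.

\emph{Uniqueness.} Let $A$ and $B$ be two such algebras, and let $f\colon K_A\to K_B$ be an equivalence. Form the finite quotients $X_n$ of Theorem \ref{DM} using the basis $\cB$. By Lemma \ref{finiteKK}, the restriction of $f$ to $\cO(X_n)$ comes from a unique class in $\KK(X_n;A,B)$. By uniqueness, these classes are compatible as $n$ varies. By Theorem \ref{DM}(1), their images in $E$-theory lift to a class $\xi\in E(X;A,B)$.

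For $U\in\cB$, the map $K_*(A(U))\to K_*(B(U))$ induced by $\xi$ is $\pi_*f(U)$, so it is bijective. Passing to directed unions, $\xi$ induces a bijection for every open $U$. The algebras $A(U)$ and $B(U)$ are nuclear and satisfy the UCT, so the image of $\xi$ in $E(A(U),B(U))$ is invertible. By Theorem \ref{DM}(2), the class $\xi$ is invertible.

Tight algebras are continuous. By Theorem \ref{KG}(2), the class $\xi$ therefore comes from an invertible class in $\KK(X;A,B)$. By Theorem \ref{KG}(4), that class is induced by an equivariant isomorphism.
\end{proof}

Every algebra of Kirchberg type is tight over its primitive ideal space, which is a Dini space, and its cosheaf is countable. Theorem \ref{thmB} follows.

\end{document}
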